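\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Lp}{\mathrm{L}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\co}{\colon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\df}{\overset{\mathrm{def}}{=}}
\newcommand{\III}{\mathrm{III}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

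\begin{document}
\title{\bfseries Isomorphic classification of hyperfinite noncommutative $\Lp^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $1\leq p<\infty$ with $p\neq2$. We prove that the noncommutative $\Lp^p$-space of a von Neumann algebra of type III is never isomorphic, as a Banach space, to a subspace of the $\Lp^p$-space of a semifinite algebra. More generally, any isomorphic embedding of $\Lp^p(\M)$ into $\Lp^p(\N)$, with $\M$ of type III, produces an equivariant Markov map between the flows of weights. When $\M$ is hyperfinite, we show that such a map in turn produces a copy of $\Lp^p(\M)$ which is the range of a completely positive contractive projection on $\Lp^p(\N)$. Hence the $\Lp^p$-spaces of the hyperfinite algebras which are not semifinite are classified up to isomorphism by the flow of weights, taken up to Markov equivalence. Together with the semifinite case, due to Haagerup, Rosenthal and Sukochev [Memoirs AMS 2003], this settles the isomorphism problem for all hyperfinite algebras with separable predual.
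\end{abstract}

\tableofcontents

\section{Introduction}

Two questions run through the Banach space theory of $\Lp^p$-spaces: which subspaces are ranges of projections, and how much of the underlying object can be read from the norm. For $1\leq p<\infty$ with $p\neq 2$, the commutative picture is classical. The range of a contractive projection is again an $\Lp^p$-space \cite{And66}, and a separable infinite-dimensional $\Lp^p$-space is isomorphic either to $\ell^p$ or to $\Lp^p(0,1)$.

In the noncommutative setting, the isometric theory is closely tied to conditional expectations. After the analysis of Schatten spaces by Arazy and Friedman \cite{ArF92}, Arhancet and Raynaud \cite{ArR19} showed that a 2-positive contractive projection on $\Lp^p(\N)$ acts, on a corner of $\N$, as a normal conditional expectation. Junge, Ruan and Sherman \cite{JRS05} had obtained a parallel description of the 2-isometries from $\Lp^p(\M)$ into $\Lp^p(\N)$. See also \cite{Arh26} for recent work in this direction. These results give no information on isomorphic embeddings or on projections of large norm.

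The isomorphic theory is well developed for semifinite algebras. Sukochev \cite{Suk96} and Haagerup, Rosenthal and Sukochev \cite{HRS03} proved that the Banach space $\Lp^p(\M)$ separates finite algebras from infinite ones. The memoir \cite{HRS03} shows that the infinite-dimensional hyperfinite \emph{semifinite} algebras give exactly thirteen isomorphism types. It also shows that the hyperfinite factors of type $\III_\lambda$, where $0<\lambda\leq1$, give a single type. The classification in type III was left open. As far as we know, it was not even known, for any $p\neq2$, whether the hyperfinite factors of types $\mathrm{II}_\infty$ and $\III_1$ have isomorphic $\Lp^p$-spaces. We refer to \cite{PiX03} for a survey.

More is known for operator spaces. The space $\mathrm{OH}$ embeds completely isomorphically in the predual of a type III factor \cite{Jun05}, but in no semifinite predual \cite{Pis04}. The work closest to ours is that of Haagerup and Musat \cite{HaM09}, who studied preduals of hyperfinite factors up to \emph{complete} isomorphism. They separated the semifinite factors from those of type III, constructed a one-parameter family of factors of type $\III_0$ with distinct preduals, and characterized the class of the factor of type $\III_1$ by means of the flow of weights. Their arguments use complete boundedness.

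In this paper, von Neumann algebras have separable predual. We denote by $(\Z_\M,\theta)$ the flow of weights of $\M$, that is, the center of the crossed product of $\M$ by a modular group, equipped with the dual action. We write
\[
\M\preceq\N
\]
if there exists a unital normal positive map $\Phi\co\Z_\N\to\Z_\M$ with $\Phi\circ\theta_s=\theta_s\circ\Phi$ for all $s\in\R$. The two flows are \emph{Markov equivalent} if $\M\preceq\N$ and $\N\preceq\M$. Our main result says that this relation, which only involves commutative algebras, governs the existence of Banach space embeddings.

\begin{thm}[Main Theorem]
\label{main}
Let $\M$ be a von Neumann algebra of type III and let $\N$ be any von Neumann algebra. Let $1\leq p<\infty$ with $p\neq2$.
\begin{enumerate}
\item If the Banach space $\Lp^p(\M)$ is isomorphic to a subspace of $\Lp^p(\N)$, then $\M\preceq\N$. In particular, $\N$ is not semifinite.
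\item If $\M$ is hyperfinite, the following conditions are equivalent.
\begin{enumerate}
\item The Banach space $\Lp^p(\M)$ is isomorphic to a subspace of $\Lp^p(\N)$.
\item We have $\M\preceq\N$.
\item For some projection $e\in\N$, the algebra $\M$ is isomorphic to the range of a normal faithful conditional expectation on $e\N e$.
\item The space $\Lp^p(\M)$ is completely isometric and completely order isomorphic to the range of a completely positive contractive projection on $\Lp^p(\N)$.
\end{enumerate}
\end{enumerate}
\end{thm}

So the subspaces described in \cite{ArR19} account, up to isomorphism, for all the hyperfinite $\Lp^p$-spaces of type III that can be found inside $\Lp^p(\N)$. No complementation and no matricial assumption is made in (a). The classification follows.

\begin{thm}
\label{classification}
Let $\M$ and $\N$ be hyperfinite von Neumann algebras, not both semifinite. Let $1\leq p<\infty$ with $p\neq2$. The following conditions are equivalent.
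\begin{enumerate}
\item The Banach spaces $\Lp^p(\M)$ and $\Lp^p(\N)$ are isomorphic.
\item Each of them is isomorphic to a subspace of the other.
\item The flows of weights of $\M$ and $\N$ are Markov equivalent.
\item The operator spaces $\Lp^p(\M)$ and $\Lp^p(\N)$ are completely isomorphic.
\end{enumerate}
\end{thm}

In particular, the answer does not depend on $p$. The theorems of \cite{HaM09} then carry over to Banach spaces and to all exponents. We denote by $\mathcal R_\infty$ the hyperfinite factor of type $\III_1$.

\begin{cor}
\label{cor}
Let $1\leq p<\infty$ with $p\neq2$.
\begin{enumerate}
\item The space $\Lp^p(\mathcal R_\infty)$ is isomorphic to a subspace of $\Lp^p(\N)$ if and only if the flow of weights of $\N$ has an invariant normal state. For a hyperfinite $\N$, this happens if and only if the two spaces are isomorphic.
\item There are continuum many hyperfinite factors of type $\III_0$ whose $\Lp^p$-spaces are pairwise non-isomorphic as Banach spaces.
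\end{enumerate}
\end{cor}

The flow of weights does not detect amenability, so (b) does not imply (c) in Theorem \ref{main} without hyperfiniteness. We do not decide whether (a) implies (c) in general.

\paragraph{Approach of the paper}
The number $\norm{y}_p^p$ is, up to a constant, the total mass of a measure on the flow of weights of $\N$, namely
\[
z\mapsto\tau\big(zf(|y|^2)\big),\qquad z\in\Z_\N,
\]
where $f$ is a suitable function, concave if $p<2$ and convex if $p>2$. Composing with an embedding $T\co\Lp^p(\M)\to\Lp^p(\N)$ gives a measure $\nu(x)$ for every $x\in\Lp^p(\M)$. We forget $T$ and keep only four properties of the map $\nu$, which we call a gauge.

For a hyperfinite $\M$, we average $\nu(uxv)$ over unitaries, first on one side and then on the other. The danger is that the limit becomes singular. Proposition \ref{averaging} shows that a fixed proportion of the mass remains normal, because random sums of the vectors $ux$ grow like $m^{1/2}$ while disjoint measures would give $m^{1/p}$. By a theorem of Haagerup and St\o rmer \cite{HaS90}, the averaged gauge is then a function on a cone of measures on the flow of $\M$. It is subadditive or superadditive, and a limit over finer and finer decompositions makes it linear. This gives $\M\preceq\N$.

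In the other direction, the same theorem of \cite{HaS90} classifies the embeddings with expectation of finite-dimensional algebras. An approximate intertwining then realizes any Markov map by an embedding with expectation. This also reduces the first part of Theorem \ref{main} to the hyperfinite case.

Several ideas have known antecedents. The use of rows and columns to obtain uniform integrability comes from \cite{HRS03}, and the splitting into a regular part and disjoint parts goes back to \cite{KaP62}. Limits over refining partitions are used for operators on commutative $\Lp^p$-spaces in \cite{Kal78} and \cite{JMST79}. The flow of weights appears as an obstruction in \cite{HaM09}. Approximate intertwinings are due to Elliott \cite{Ell93}.

\paragraph{Structure of the paper}
Section \ref{sec-prelim} collects the results that we use. Gauges are introduced in Section \ref{sec-gauges} and averaged in Section \ref{sec-averaging}. Section \ref{sec-markov} extracts a Markov map from an invariant gauge. Section \ref{sec-realization}, which is independent of the three previous ones, passes from Markov maps to conditional expectations. The theorems are proved in Section \ref{sec-proofs}.

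\section{Haagerup's noncommutative $\Lp^p$-spaces and the flow of weights}
\label{sec-prelim}

We follow \cite{Ter81} and \cite{Tak03}. Let $\tilde\M$ be the crossed product of $\M$ by the modular group of a normal semifinite faithful weight. It carries the dual action $\theta$ and a normal semifinite faithful trace $\tau$ with $\tau\circ\theta_s=\e^{-s}\tau$. The space $\Lp^p(\M)$ consists of the $\tau$-measurable operators $x$ such that $\theta_s(x)=\e^{-s/p}x$ for all $s\in\R$. We identify $\Lp^1(\M)$ with $\M_*$ by means of the functional $\tr$. We have
\begin{equation}
\label{distribution}
\tau\big(1_{(r,\infty)}(|x|)\big)=r^{-p}\norm{x}_p^p,\qquad x\in\Lp^p(\M),\ r>0.
\end{equation}
For $1\leq p<\infty$, we will use the generalized Powers--St\o rmer inequality \cite[Appendix]{HiN89}
\begin{equation}
\label{PS}
\norm{h^{1/p}-k^{1/p}}_p^p\leq\norm{h-k}_1,\qquad h,k\in\Lp^1(\M)_+.
\end{equation}
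Moreover, for $x\in\Lp^p(\M)$, the map $a\mapsto ax$ is continuous on bounded subsets of $\M$, from the strong topology to the norm topology \cite[Lemma 2.3]{Jun02}.

\paragraph{The flow of weights}
Let $\Z_\M$ be the center of $\tilde\M$ and let $E_\M$ be its predual, which is a commutative $\Lp^1$-space. For $t\in\R$ and a bounded functional $\omega$ on $\Z_\M$, we set
\[
D_t\omega\df\e^t\,\omega\circ\theta_t.
\]
A \emph{Markov map} is a positive linear map $K\co E_\M\to E_\N$ which commutes with the operators $D_t$ and preserves the norm of positive elements. By duality, $\M\preceq\N$ if and only if such a map exists.

Normal semifinite weights on $\M$ correspond to the positive selfadjoint operators $k$ affiliated with $\tilde\M$ such that $\theta_s(k)=\e^{-s}k$ for all $s$ \cite[Chapter II]{Ter81}. Traces correspond to those which are affiliated with $\Z_\M$. So $\M$ is of type III if and only if no non-zero operator $k$ of this kind is affiliated with $\Z_\M$. If $\M$ is semifinite, then $\Z_\M$ is the tensor product of the center of $\M$ with $\Lp^\infty(\R)$, and $\theta$ acts by translation. We write $\M=\M_{\mathrm{sf}}\oplus\M_\III$ for the decomposition into the semifinite and type III parts.

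\begin{lemma}
\label{flows}
Let $\M$ and $\N$ be non-zero von Neumann algebras.
\begin{enumerate}
\item If $\M$ is semifinite, then $\M\preceq\N$.
\item If $\M$ is of type III and $\M\preceq\N$, then $\N_\III\neq0$ and $\M\preceq\N_\III$.
\item If $\M$ is of type III, there exists a hyperfinite algebra of type III with the same flow of weights as $\M$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Fix a normal state $\omega$ on $\Z_\N$, and let $\Phi(z)$ be the function $t\mapsto\omega(\theta_{-t}(z))$, viewed in $\Lp^\infty(\R)\subset\Z_\M$.

2. Let $\Phi\co\Z_\N\to\Z_\M$ be unital, normal, positive and equivariant. It suffices to show that $\Phi(c)=0$, where $c$ is the unit of $\N_{\mathrm{sf}}$. There is a projection $q\leq c$ in $\Z_\N$ such that $\theta_s(q)$ decreases from $c$ to $0$ as $s$ goes from $-\infty$ to $+\infty$. If $\Phi(c)\neq0$ then $\Phi(q)\neq0$, so the projection $r\df1_{(\varepsilon,\infty)}(\Phi(q))$ is non-zero for some $\varepsilon>0$. The projections $\theta_s(r)$ decrease, and they tend to $0$ since $\varepsilon\theta_s(r)\leq\Phi(\theta_s(q))$. The integral $k\df\int_\R\e^s\theta_s(r)\dd s$ is bounded by $\e^n$ on $1-\theta_n(r)$. Thus it is a non-zero positive selfadjoint operator affiliated with $\Z_\M$. It satisfies $\theta_t(k)=\e^{-t}k$, which is impossible in type III.

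3. This is a standard construction, see \cite{CoT77}. Realize the flow as a nonsingular action $(S_s)$ on a probability space $(X,\mu)$, and let $\delta(s,\cdot)$ be the logarithm of $\mathrm d(\mu\circ S_s)/\mathrm d\mu$. Let $(Q,\beta,\tau_0)$ be the crossed product of $\mathcal R_\infty$ by a modular group, with its dual action and its trace. The algebra $Q$ is a factor. The formula
\[
(\alpha_sa)(S_sx)\df\beta_{s+\delta(s,x)}(a(x))
\]
defines an action on $\Lp^\infty(X;Q)$ which multiplies the trace $\mu\otimes\tau_0$ by $\e^{-s}$. By Takesaki duality \cite[Theorem XII.1.1]{Tak03}, the flow of weights of $\Lp^\infty(X;Q)\rtimes_\alpha\R$ is the given one. This algebra is injective, hence hyperfinite \cite{Con76}. It is of type III by the criterion above.
\end{proof}

\paragraph{Unitary orbits of normal functionals}
For $h\in\Lp^1(\M)_+$, define $\widehat h\in E_\M^+$ by
\[
\widehat h(z)\df\tau\big(z\,1_{(1,\infty)}(h)\big),\qquad z\in\Z_\M.
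\]
Then $\norm{\widehat h}=\norm{h}_1$ by \eqref{distribution}. Let $k\in\Lp^1(\M)_+$ satisfy $hk=0$, and let $w\in\M$ be a partial isometry such that $w^*w$ dominates the support $s(h)$. The definition gives
\begin{equation}
\label{hat}
\widehat{\e^th}=D_t\widehat h,\qquad \widehat{whw^*}=\widehat h,\qquad \widehat{h+k}=\widehat h+\widehat k.
\end{equation}
In particular, $\widehat h$ belongs to the cone
\[
\mathcal P_\M\df\{\chi\in E_\M^+ : D_t\chi\geq\chi\text{ for all }t\geq0\}.
\]
The following is the Main Theorem of \cite{HaS90}.

\begin{thm}[Haagerup--St\o rmer]
\label{HS}
For any $h,k\in\Lp^1(\M)_+$, we have
\[
\norm{\widehat h-\widehat k}=\inf\{\norm{uhu^*-k}_1 : u\in\M\text{ unitary}\}.
\]
If $\M$ is of type III, every element of $\mathcal P_\M$ is of the form $\widehat h$.
\end{thm}

\paragraph{Embeddings with expectation}
An \emph{expected embedding} $\pi\co\M\to\N$ is an injective normal $*$-homomorphism, not necessarily unital, together with a normal faithful conditional expectation from $\pi(1)\N\pi(1)$ onto $\pi(\M)$. It induces completely positive complete isometries
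\[
\pi_p\co\Lp^p(\M)\to\Lp^p(\N),\qquad 1\leq p<\infty.
\]
These maps are $\M$-bimodular and respect adjoints, products and powers. Their ranges are the ranges of completely positive, completely contractive projections, see \cite[Sections 2 and 3]{ArR19}. The restriction map $R_\pi\co\N_*\to\M_*$, $\varphi\mapsto\varphi\circ\pi$, is a contraction with $R_\pi\pi_1=\mathrm{Id}$.

We need two more published results. The first one is the case $p=1$ of the main theorem of \cite{JRS05}. The second one says that a hyperfinite predual is a rigid $\mathcal{OL}_1$-space \cite{EfR98}, \cite{JRX05}.

\begin{thm}[Junge--Ruan--Sherman]
\label{JRS}
Let $J\co\Lp^1(\M)\to\Lp^1(\N)$ be a linear map such that $\mathrm{Id}\otimes J$ is an isometry from $\Lp^1(\mathrm M_2(\M))$ into $\Lp^1(\mathrm M_2(\N))$. Then $J=w\pi_1(\cdot)$ for an expected embedding $\pi\co\M\to\N$ and a partial isometry $w\in\N$ with $w^*w=\pi(1)$.
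\end{thm}

\begin{thm}[Effros--Ruan]
\label{ER}
Let $\M$ be hyperfinite and let $\varepsilon>0$. Every finite subset of $\Lp^1(\M)$ lies within $\varepsilon$ of the range of a complete isometry $\Lp^1(\F)\to\Lp^1(\M)$, for some finite-dimensional von Neumann algebra $\F$.
\end{thm}

\section{Gauges with values in the flow of weights}
\label{sec-gauges}

From now on, we fix $1\leq p<\infty$ with $p\neq2$. Inequalities between elements of $E_\N$ refer to the natural order of functionals.

\begin{defi}
A map $\nu\co\Lp^p(\M)\to E_\N^+$ is a \emph{gauge} if there exist constants $0<a\leq b$ such that, for all $x,y\in\Lp^p(\M)$, $t\in\R$ and $0<\delta<1$,
\begin{align}
&a\norm{x}_p^p\leq\norm{\nu(x)}\leq b\norm{x}_p^p,\label{G1}\\
&\nu(\pm\e^{t/p}x)=D_t\nu(x),\label{G2}\\
&\nu(x+y)\leq(1-\delta)^{-2p}\nu(x)+\delta^{-2p}\nu(y),\label{G3}\\
&\tfrac12\big(\nu(x+y)+\nu(x-y)\big)
\begin{cases}\leq\nu(x)+\nu(y)&\text{if }p<2,\\ \geq\nu(x)+\nu(y)&\text{if }p>2.\end{cases}\label{G4}
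\end{align}
\end{defi}

A gauge is norm continuous. Indeed, applying \eqref{G3} to $x'=x+(x'-x)$ and to $x=x'+(x-x')$, we get
\[
\norm{\nu(x')-\nu(x)}\leq b\big((1-\delta)^{-2p}-1\big)\big(\norm{x}_p^p+\norm{x'}_p^p\big)+2b\,\delta^{-2p}\norm{x'-x}_p^p.
\]

To construct gauges, we use the increasing function $f\co[0,\infty)\to[0,\infty)$ defined by
\[
f(t)\df\frac t{1+t}\quad\text{if }p<2,
\qquad\qquad
f(t)\df\begin{cases}t^p&(t\leq1)\\1+p(t-1)&(t\geq1)\end{cases}\quad\text{if }p>2.
\]
If $p<2$, it is concave and $f(ct)\leq cf(t)$ for $c\geq1$. If $p>2$, it is convex and $f(ct)\leq c^pf(t)$ for $c\geq1$. In both cases $c_p\df p\int_0^\infty f(r^2)r^{-p-1}\dd r$ is finite, and \eqref{distribution} gives
\begin{equation}
\label{mass}
\tau\big(f(|y|^2)\big)=c_p\norm{y}_p^p
\end{equation}
for any element $y$ of a Haagerup $\Lp^p$-space.

We recall from \cite[Lemma 2.5, Corollary 2.8 and Proposition 4.6]{FaK86} the behaviour of the map $A\mapsto\tau(f(A))$ on the positive measurable operators of a semifinite algebra. It is increasing. It is concave and subadditive when $f$ is concave, and it is convex and superadditive when $f$ is convex.

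\begin{prop}
\label{existence}
If $T\co\Lp^p(\M)\to\Lp^p(\N)$ is an isomorphic embedding, then
\[
\nu(x)(z)\df\tau\big(z\,f(|Tx|^2)\big),\qquad z\in\Z_\N,
\]
defines a gauge.
\end{prop}

\begin{proof}
Property \eqref{G1} follows from \eqref{mass}. The other properties are stable under composition with a linear map, so we may assume that $T$ is the identity. Since $\e^{t/p}x=\theta_{-t}(x)$ and $\tau\circ\theta_{-t}=\e^t\tau$, we have \eqref{G2}.

It suffices to test \eqref{G3} and \eqref{G4} on a projection $z\in\Z_\N$, and we apply the facts just recalled to the algebra $z\tilde\N$. The identity
\[
\tfrac12\big(|x+y|^2+|x-y|^2\big)=|x|^2+|y|^2
\]
gives \eqref{G4}. For \eqref{G3}, we start from
\[
|x+y|^2\leq(1-\delta)^{-1}|x|^2+\delta^{-1}|y|^2.
\]
If $p<2$, subadditivity yields $\nu(x+y)\leq(1-\delta)^{-1}\nu(x)+\delta^{-1}\nu(y)$. If $p>2$, we view the right-hand side as a convex combination of $(1-\delta)^{-2}|x|^2$ and $\delta^{-2}|y|^2$, and we obtain $\nu(x+y)\leq(1-\delta)^{1-2p}\nu(x)+\delta^{1-2p}\nu(y)$. Both bounds imply \eqref{G3}.
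\end{proof}

The same facts give the easy half of the noncommutative Khintchine inequalities. Let $u_1,\dots,u_m$ be unitaries of $\M$, let $x\in\Lp^p(\M)$ and let $\varepsilon_1,\dots,\varepsilon_m$ be independent random signs. Then $\E|\sum_k\varepsilon_ku_kx|^2=m|x|^2$. By \eqref{mass} and concavity or convexity, we deduce that
\begin{equation}
\label{khintchine}
\E\Big\|\sum_{k=1}^m\varepsilon_ku_kx\Big\|_p^p
\begin{cases}\leq m^{p/2}\norm{x}_p^p&\text{if }p<2,\\ \geq m^{p/2}\norm{x}_p^p&\text{if }p>2.\end{cases}
\end{equation}

\section{Averaging over the unitary group}
\label{sec-averaging}

Any $\omega\in\Z_\N^*$ splits into a normal part $\omega^{\mathrm{nor}}\in E_\N$ and a singular part $\omega^{\mathrm{sing}}$ \cite[Section III.2]{Tak02}. The map $\omega\mapsto\omega^{\mathrm{nor}}$ is linear, positive and contractive, and it commutes with each $D_t$. We fix a free ultrafilter $\mathcal U$ on the integers.

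\begin{lemma}
\label{splitting}
Let $(\omega_n)$ be a bounded sequence in $E_\N^+$ and let $\omega\in\Z_\N^*$ be its weak* limit along $\mathcal U$. For any $m\geq1$ and any $\varepsilon>0$, there exist indices $n_1,\dots,n_m$ and mutually orthogonal projections $z_1,\dots,z_m\in\Z_\N$ such that
\[
\omega_{n_k}(z_k)\geq\norm{\omega^{\mathrm{sing}}}-\varepsilon
\quad\text{and}\quad
\omega_{n_k}(1-z_k)\leq\norm{\omega^{\mathrm{nor}}}+\varepsilon,\qquad 1\leq k\leq m.
\]
\end{lemma}

\begin{proof}
Suppose that $n_1,\dots,n_{k-1}$ have been chosen. The functional $\omega^{\mathrm{sing}}$ is disjoint from the normal functional $\sum_{j<k}\omega_{n_j}$. So there is a projection $e_k\in\Z_\N$ with
\[
\omega^{\mathrm{sing}}(1-e_k)<\frac\varepsilon2
\quad\text{and}\quad
\sum_{j<k}\omega_{n_j}(e_k)<\frac\varepsilon{2m}.
\]
Then $\omega(e_k)>\norm{\omega^{\mathrm{sing}}}-\frac\varepsilon2$ and $\omega(1-e_k)<\norm{\omega^{\mathrm{nor}}}+\frac\varepsilon2$. We choose $n_k$ so that these two inequalities hold with $\omega_{n_k}$ in place of $\omega$ on the left. Finally, we put $z_k\df e_k\prod_{j>k}(1-e_j)$ and observe that $\omega_{n_k}(e_k-z_k)\leq\frac\varepsilon2$.
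\end{proof}

The next proposition is the heart of the paper.

\begin{prop}
\label{averaging}
Let $\M$ be hyperfinite. If there exists a gauge $\Lp^p(\M)\to E_\N^+$, then there exists a gauge $\nu$ such that $\nu(uxv)=\nu(x)$ for all $x\in\Lp^p(\M)$ and all unitaries $u,v\in\M$.
\end{prop}

\begin{proof}
Choose an increasing sequence of finite-dimensional unital $*$-subalgebras of $\M$ with weak* dense union, and let $G_n$ be their unitary groups. By Kaplansky's theorem, $\bigcup_nG_n$ is strongly dense in the unitary group of $\M$. Given a gauge $\nu$ with constants $a$ and $b$, we set
\[
\nu_n(x)\df\int_{G_n}\nu(ux)\dd u
\qquad\text{and}\qquad
\nu'(x)\df\Big(\mathrm{w}^*\text{-}\lim_{n,\,\mathcal U}\nu_n(x)\Big)^{\mathrm{nor}},
\]
where $\mathrm du$ is the Haar probability measure. Properties \eqref{G2}, \eqref{G3}, \eqref{G4} and the upper bound in \eqref{G1} survive each of the three operations. We now prove that $\nu'$ satisfies a lower bound as in \eqref{G1}.

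Fix $x$, $m\geq1$ and $\varepsilon>0$. Apply Lemma \ref{splitting} to $\omega_n\df\nu_n(x)$, so that $\omega^{\mathrm{nor}}=\nu'(x)$. Let $u_1,\dots,u_m$ be independent random unitaries, with $u_k$ Haar distributed on $G_{n_k}$. Then $\E\,\nu(u_kx)=\omega_{n_k}$. Since $-1\in G_{n_k}$, the joint law of the $u_k$ is invariant under changes of signs. Hence \eqref{khintchine} also holds for $\E\norm{\sum_ku_kx}_p^p$.

\smallskip
\emph{Case $p<2$.} Put $y\df\frac12\sum_ju_jx$. For each $k$, the vector $u_kx-y$ has the same law as $y$. By \eqref{G3} with $\delta=\frac12$, we have $\nu(u_kx)\leq4^p(\nu(y)+\nu(u_kx-y))$. Therefore $\omega_{n_k}\leq2\cdot4^p\,\E\,\nu(y)$. We evaluate at $z_k$ and sum over $k$. As the $z_k$ are orthogonal, this gives
\[
m\big(\norm{\omega^{\mathrm{sing}}}-\varepsilon\big)
\leq2\cdot4^p\,\E\norm{\nu(y)}
\overset{\eqref{G1}}{\leq}2\cdot4^pb\,\E\norm{y}_p^p
\overset{\eqref{khintchine}}{\leq}2^{p+1}b\,m^{p/2}\norm{x}_p^p.
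\]
Since $m$ and $\varepsilon$ are arbitrary and $p<2$, we get $\omega^{\mathrm{sing}}=0$. Thus
\[
\norm{\nu'(x)}=\omega(1)=\lim_{n,\,\mathcal U}\norm{\nu_n(x)}\geq a\norm{x}_p^p.
\]

\smallskip
\emph{Case $p>2$.} Put $y\df\sum_ju_jx$ and $C_m\df4^{pm}$. Repeated use of \eqref{G3} with $\delta=\frac12$ gives, for each $k$,
\[
\E\,\nu(y)\leq4^p\omega_{n_k}+C_m\sum_{j\neq k}\omega_{n_j}\leq C_m\sum_j\omega_{n_j}.
\]
We evaluate the first bound at $z_k$ and the second one at $1-\sum_kz_k$. Adding up, we obtain
\[
\E\norm{\nu(y)}\leq4^p\sum_k\omega_{n_k}(z_k)+C_m\sum_j\omega_{n_j}(1-z_j)
\leq4^pb\,m\norm{x}_p^p+mC_m\big(\norm{\nu'(x)}+\varepsilon\big).
\]
On the other hand, $\E\norm{\nu(y)}\geq a\,m^{p/2}\norm{x}_p^p$ by \eqref{G1} and \eqref{khintchine}. Since $p>2$, we can fix $m$, independently of $x$, such that $a\,m^{p/2-1}\geq4^pb+1$. Letting $\varepsilon\to0$, we conclude that $\norm{\nu'(x)}\geq C_m^{-1}\norm{x}_p^p$.

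\smallskip
So $\nu'$ is a gauge, and in particular it is continuous. If $u\in G_l$, then $\nu_n(ux)=\nu_n(x)$ for $n\geq l$, whence $\nu'(ux)=\nu'(x)$. By density, this holds for every unitary $u\in\M$.

The map $x\mapsto\nu'(x^*)$ is a gauge which is invariant under right multiplication by unitaries. We apply the same construction to it. The resulting gauge is left invariant, and it remains right invariant.
\end{proof}

\section{From invariant gauges to Markov maps}
\label{sec-markov}

\begin{prop}
\label{markov}
Let $\M$ be of type III. Suppose that there exists a gauge $\nu\co\Lp^p(\M)\to E_\N^+$ such that $\nu(uxv)=\nu(x)$ for all $x$ and all unitaries $u,v\in\M$. Then $\M\preceq\N$.
\end{prop}

\begin{proof}
We first transfer $\nu$ to the cone $\mathcal P_\M$. Let $h,k\in\Lp^1(\M)_+$ satisfy $\widehat h=\widehat k$. By Theorem \ref{HS} and \eqref{PS}, the element $k^{1/p}$ is a limit of unitary conjugates of $h^{1/p}$. Hence $\nu(h^{1/p})=\nu(k^{1/p})$. By the second part of Theorem \ref{HS}, the formula
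\[
V(\widehat h)\df\nu(h^{1/p})
\]
defines a map $V\co\mathcal P_\M\to E_\N^+$. From \eqref{G1}, \eqref{G2} and \eqref{hat}, we get
\begin{equation}
\label{V}
a\norm\chi\leq\norm{V(\chi)}\leq b\norm\chi
\quad\text{and}\quad
V(D_t\chi)=D_tV(\chi).
\end{equation}

Let $\chi_1,\chi_2\in\mathcal P_\M$. The algebra $\M$ contains two isometries with orthogonal ranges, so by \eqref{hat} we can write $\chi_i=\widehat{h_i}$ with $h_1h_2=0$. Then $\widehat{h_1+h_2}=\chi_1+\chi_2$ and
\[
h_1^{1/p}+h_2^{1/p}=(h_1+h_2)^{1/p},\qquad
h_1^{1/p}-h_2^{1/p}=\big(1-2s(h_2)\big)(h_1+h_2)^{1/p}.
\]
The gauge takes the value $V(\chi_1+\chi_2)$ on both elements. So \eqref{G4} says that $V$ is subadditive if $p<2$ and superadditive if $p>2$.

Next, we linearize $V$. For $\omega\in E_\M^+$, put $A\omega\df\int_{-\infty}^0D_t\omega\dd t$. Since $D_sA\omega=\int_{-\infty}^sD_t\omega\dd t$, we have $A\omega\in\mathcal P_\M$. The map $A$ is additive, preserves the norm and commutes with the operators $D_t$. By the Riesz decomposition property, the finite decompositions $\omega=\sum_i\omega_i$ in $E_\M^+$ are directed by refinement. The corresponding net $\sum_iV(A\omega_i)$ is increasing if $p<2$ and decreasing if $p>2$. By \eqref{V}, its terms have norm between $a\norm\omega$ and $b\norm\omega$. A bounded monotone net in an $\Lp^1$-space converges in norm, so we may define
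\[
K_0\omega\df\lim\sum_iV(A\omega_i).
\]
The decompositions of $\omega+\omega'$ which refine the pair $(\omega,\omega')$ are cofinal. Hence $K_0$ is additive on $E_\M^+$, and it extends to a positive linear map from $E_\M$ into $E_\N$. It commutes with each $D_t$, since $D_t$ carries the decompositions of $\omega$ onto those of $D_t\omega$.

The element $g\df K_0^*(1)$ of $\Z_\M$ is $\theta$-invariant and satisfies $a\leq g\leq b$. Consequently, $\omega\mapsto K_0(\omega(g^{-1}\cdot))$ is a Markov map.
\end{proof}

\section{From Markov maps to conditional expectations}
\label{sec-realization}

This section is devoted to the following statement.

\begin{thm}
\label{realization}
Let $\M$ be hyperfinite and let $\N$ be of type III. If $\M\preceq\N$, there exists an expected embedding of $\M$ into $\N$.
\end{thm}

We fix a Markov map $K\co E_\M\to E_\N$. Note that $K(\mathcal P_\M)\subset\mathcal P_\N$. If $\F$ is a finite-dimensional von Neumann algebra, we denote by $(e^\alpha_{ij})$ a system of matrix units, where $\alpha$ labels the simple summands. We identify each $\Lp^r(\F)$ with $\F$ by using the trace which is equal to $1$ on minimal projections. Two expected embeddings $\pi\co\F\to\M$ and $\rho\co\F\to\N$ are said to be \emph{compatible} if
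\begin{equation}
\label{compatible}
\widehat{\rho_1(k)}=K\,\widehat{\pi_1(k)},\qquad k\in\F_+.
\end{equation}
This relation is preserved when $\rho$ is conjugated by a unitary of $\N$. To such a pair, we attach the contractions
\[
P\df\pi_1R_\pi\co\Lp^1(\M)\to\Lp^1(\M)
\quad\text{and}\quad
J\df\rho_1R_\pi\co\Lp^1(\M)\to\Lp^1(\N).
\]
The map $P$ is a projection onto $\pi_1(\F)$. We have $JP=J$ and $J\pi_1=\rho_1$.

\begin{lemma}
\label{partner}
Every expected embedding $\pi\co\F\to\M$ is compatible with some expected embedding $\rho\co\F\to\N$.
\end{lemma}

\begin{proof}
By Theorem \ref{HS}, there exist $k_\alpha\in\Lp^1(\N)_+$ such that $\widehat{k_\alpha}=K\widehat{\pi_1(e^\alpha_{11})}$. These elements have norm one. Since $\N$ is properly infinite, it contains partial isometries $w_{\alpha i}$ with $w_{\alpha i}^*w_{\alpha i}=s(k_\alpha)$ and with mutually orthogonal ranges. Put $\rho(e^\alpha_{ij})\df w_{\alpha i}w_{\alpha j}^*$. The formula
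\[
x\mapsto\sum_{\alpha,i,j}\tr(k_\alpha w_{\alpha i}^*xw_{\alpha j})\,\rho(e^\alpha_{ij})
\]
defines a normal faithful conditional expectation from $\rho(1)\N\rho(1)$ onto $\rho(\F)$. It gives $\rho_1(e^\alpha_{ij})=w_{\alpha i}k_\alpha w_{\alpha j}^*$, so \eqref{compatible} holds for $k=e^\alpha_{11}$.

A general $k\in\F_+$ is a sum $\sum_l\e^{t_l}q_l$, where the $q_l$ are orthogonal minimal projections and $q_l$ is equivalent to $e^{\alpha(l)}_{11}$. By \eqref{hat}, we have
\[
\widehat{\pi_1(k)}=\sum_lD_{t_l}\widehat{\pi_1(e_{11}^{\alpha(l)})},
\]
and the same formula holds for $\rho$. Since $K$ commutes with the $D_t$, we obtain \eqref{compatible}.
\end{proof}

\begin{lemma}
\label{exhaustion}
There exist finite-dimensional algebras $\F_n$ and expected embeddings $\pi^n\co\F_n\to\M$ such that, for $r\in\{1,2\}$ and every $x\in\Lp^r(\M)$, the distance from $x$ to $\pi^n_r(\F_n)$ tends to $0$.
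\end{lemma}

\begin{proof}
By separability and Theorems \ref{ER} and \ref{JRS}, there are expected embeddings $\pi^n$ and partial isometries $w_n$, with $w_n^*w_n=\pi^n(1)$, such that every $h\in\Lp^1(\M)_+$ is the limit of a sequence $w_n\pi^n_1(k_n)$ with $k_n\in\F_n$. The modulus is continuous on $\Lp^1(\M)$ \cite[Proposition III.4.10]{Tak02}, so $\pi^n_1(|k_n|)\to h$. By \eqref{PS}, we also have $\pi^n_2(|k_n|^{1/2})\to h^{1/2}$. It remains to take linear combinations.
\end{proof}

The next lemma is a form of Uhlmann's theorem \cite{Uhl76}.

\begin{lemma}
\label{uhlmann}
For any $\xi_1,\dots,\xi_d,\eta_1,\dots,\eta_d\in\Lp^2(\N)$, we have
\[
\inf_u\sum_i\norm{u\eta_i-\xi_i}_2^2\leq\sum_{i,j}\norm{\eta_i^*\eta_j-\xi_i^*\xi_j}_1,
\]
where $u$ runs through the unitaries of $\N$.
\end{lemma}

\begin{proof}
Let $\xi,\eta\in\Lp^2(\mathrm M_d(\N))$ be the matrices with first rows $(\xi_i)$ and $(\eta_i)$, the other rows being zero. Consider their polar decompositions $\xi=w|\xi|$ and $\eta=v|\eta|$. The contraction $c\df wv^*$ lies in the upper left corner, which is a copy of $\N$, and $\tr(\xi^*c\eta)=\tr(|\xi||\eta|)$. By the Russo--Dye theorem, $c$ belongs to the closed convex hull of the unitaries of $\N$. Hence $\sup_u\operatorname{Re}\tr(\xi^*u\eta)\geq\tr(|\xi||\eta|)$. It follows that
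\[
\inf_u\norm{u\eta-\xi}_2^2\leq\big\||\eta|-|\xi|\big\|_2^2\overset{\eqref{PS}}{\leq}\norm{\eta^*\eta-\xi^*\xi}_1.\qedhere
\]
\end{proof}

We fix a sequence $(\pi^n)$ as in Lemma \ref{exhaustion}. The associated projections $P^n$ converge strongly to the identity of $\Lp^1(\M)$.

\begin{lemma}
\label{step}
Let $(\pi,\rho)$ be a compatible pair on $\F$, with associated maps $P$ and $J$. There exist expected embeddings $\rho^n\co\F_n\to\N$, compatible with $\pi^n$, whose associated maps $J^n$ satisfy $\norm{J^nP-J}\to0$.
\end{lemma}

\begin{proof}
Start with any $\rho^n$ given by Lemma \ref{partner}. Choose $\zeta^n_{\alpha i}\in\F_n$ such that $\pi_2^n(\zeta^n_{\alpha i})\to\pi_2(e^\alpha_{i1})$, and put
\[
\eta^n_{\alpha i}\df\rho^n_2(\zeta^n_{\alpha i}),\qquad
\xi_{\alpha i}\df\rho_2(e^\alpha_{i1}),\qquad
h^n_\alpha\df(\eta^n_{\alpha1})^*\eta^n_{\alpha1}.
\]
Since the embeddings respect products and adjoints, we have
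\begin{equation}
\label{products}
\pi^n_1\big((\zeta^n_{\alpha i})^*\zeta^n_{\beta j}\big)\to\delta_{\alpha\beta}\delta_{ij}\,\pi_1(e^\alpha_{11})
\quad\text{and}\quad
\pi^n_1\big(\zeta^n_{\alpha i}(\zeta^n_{\alpha j})^*\big)\to\pi_1(e^\alpha_{ij}).
\end{equation}
Both $\pi^n_1$ and $\rho^n_1$ are isometries on $\Lp^1(\F_n)$. So the first convergence implies that
\[
\big\|(\eta^n_{\alpha i})^*\eta^n_{\beta j}-\delta_{\alpha\beta}\delta_{ij}\,h^n_\alpha\big\|_1\to0.
\]
The map $h\mapsto\widehat h$ is $1$-Lipschitz by Theorem \ref{HS}. Using \eqref{compatible} for both pairs, we see that
\[
\widehat{h^n_\alpha}=K\Big(\pi^n_1\big((\zeta^n_{\alpha1})^*\zeta^n_{\alpha1}\big)\Big)^{\wedge}
\longrightarrow K\widehat{\pi_1(e^\alpha_{11})}=\widehat{\rho_1(e^\alpha_{11})}.
\]
By Theorem \ref{HS} in $\N$, there exist unitaries $v^n_\alpha\in\N$ such that $(v^n_\alpha)^*h^n_\alpha v^n_\alpha\to\rho_1(e^\alpha_{11})$. Therefore
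\[
(\eta^n_{\alpha i}v^n_\alpha)^*(\eta^n_{\beta j}v^n_\beta)\to\delta_{\alpha\beta}\delta_{ij}\,\rho_1(e^\alpha_{11})=\xi_{\alpha i}^*\xi_{\beta j}.
\]
Lemma \ref{uhlmann} now provides unitaries $u_n\in\N$ such that $u_n\eta^n_{\alpha i}v^n_\alpha\to\xi_{\alpha i}$ for all $\alpha$ and $i$. The unitaries $v^n_\alpha$ cancel when we form products within one summand, and we obtain
\[
u_n\,\rho^n_1\big(\zeta^n_{\alpha i}(\zeta^n_{\alpha j})^*\big)\,u_n^*
=u_n\eta^n_{\alpha i}(\eta^n_{\alpha j})^*u_n^*\to\xi_{\alpha i}\xi_{\alpha j}^*=\rho_1(e^\alpha_{ij}).
\]
Replace $\rho^n$ by $u_n\rho^n(\cdot)u_n^*$. As $J^n$ is a contraction with $J^n\pi^n_1=\rho^n_1$, the second convergence in \eqref{products} shows that $J^n\pi_1(e^\alpha_{ij})\to\rho_1(e^\alpha_{ij})$. Since $\F$ is finite-dimensional, we conclude that $J^n\pi_1R_\pi\to\rho_1R_\pi$ in norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realization}]
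Using Lemma \ref{partner} once and Lemma \ref{step} inductively, we find a subsequence of $(\pi^n)$ and compatible embeddings into $\N$ whose associated maps, renamed $P_k$ and $J_k$, satisfy
\[
\norm{P_{k+1}P_k-P_k}\leq2^{-k}\quad\text{and}\quad\norm{J_{k+1}P_k-J_k}\leq2^{-k}.
\]
For $l>k$, telescoping gives
\[
\norm{P_{l-1}\cdots P_k-P_k}\leq2^{1-k}\quad\text{and}\quad\norm{J_lP_{l-1}\cdots P_k-J_k}\leq2^{1-k}.
\]
Hence, for any $x\in\Lp^1(\M)$,
\[
\norm{J_lx-J_kx}_1\leq\norm{x-P_kx}_1+2^{2-k}\norm x_1.
\]
So the sequence $(J_k)$ converges strongly to a linear map $J_\infty\co\Lp^1(\M)\to\Lp^1(\N)$. The maps $\pi_1$ and $\rho_1$ of each pair are complete isometries. Thus, for any $x\in\Lp^1(\mathrm M_2(\M))$,
\[
\norm{(\mathrm{Id}\otimes J_k)x}_1=\norm{(\mathrm{Id}\otimes P_k)x}_1\to\norm x_1.
\]
Consequently, $\mathrm{Id}\otimes J_\infty$ is an isometry, and Theorem \ref{JRS} supplies an expected embedding of $\M$ into $\N$.
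\end{proof}

\section{Proof of the main theorem and classification}
\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{main}]
1. By Lemma \ref{flows}, there is a hyperfinite algebra $\M_0$ of type III with the same flow of weights as $\M$. In particular $\M_0\preceq\M$, so $\Lp^p(\M_0)$ embeds isometrically into $\Lp^p(\M)$ by Theorem \ref{realization}. Hence $\Lp^p(\M_0)$ is isomorphic to a subspace of $\Lp^p(\N)$. Propositions \ref{existence}, \ref{averaging} and \ref{markov}, applied in this order, give $\M_0\preceq\N$. This is the same as $\M\preceq\N$. By the second part of Lemma \ref{flows}, we have $\N_\III\neq0$.

2. The implication (a) $\Rightarrow$ (b) has just been proved. If (b) holds, then $\M\preceq\N_\III$ by Lemma \ref{flows}, and Theorem \ref{realization} gives (c). The implication (c) $\Rightarrow$ (d) was recalled in Section \ref{sec-prelim}, and (d) $\Rightarrow$ (a) is obvious.
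\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
The implications $4\Rightarrow1\Rightarrow2$ are clear. Observe that if $\M_i\preceq\N$ for countably many algebras $\M_i$, then $\bigoplus_i\M_i\preceq\N$, since the flow of weights of a direct sum is the direct sum of the flows.

Assume 2. For the non-zero summands of $\M$, we have $\M_\III\preceq\N$ by Theorem \ref{main} and $\M_{\mathrm{sf}}\preceq\N$ by Lemma \ref{flows}. So $\M\preceq\N$. By symmetry, 3 holds.

Assume 3. We may suppose that $\M_\III\neq0$. Since $\M_\III\preceq\N$, Lemma \ref{flows} shows that $\N_\III\neq0$ and that $\M\preceq\N_\III$. The same argument now gives $\N\preceq\M_\III$. By transitivity, $\M\preceq\M_\III$ and $\N\preceq\N_\III$. It follows that $\ell^\infty(\M)\preceq\M_\III$ and $\ell^\infty(\N)\preceq\N_\III$.

Put $X\df\Lp^p(\M)$ and $Y\df\Lp^p(\N)$. By Theorem \ref{realization}, each of the spaces $Y$ and $\ell^p(X)$ is completely isometric to a completely complemented subspace of $X$. The same is true of $X$ and $\ell^p(Y)$ in $Y$. We finish with Pe\l czy\'nski's decomposition method, writing $\simeq$ for complete isomorphism. From $X\simeq\ell^p(X)\oplus X_1$, we get
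\[
X\oplus X\simeq X\oplus\ell^p(X)\oplus X_1\simeq\ell^p(X)\oplus X_1\simeq X.
\]
Similarly, $Y\oplus Y\simeq Y$. From $X\simeq Y\oplus X_2$, we deduce that $X\simeq Y\oplus Y\oplus X_2\simeq Y\oplus X$. By symmetry, $Y\simeq X\oplus Y$. Hence $X\simeq Y$, which is 4.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
1. The flow of weights of $\mathcal R_\infty$ is trivial. So $\N\preceq\mathcal R_\infty$ always holds, while $\mathcal R_\infty\preceq\N$ means that $\Z_\N$ has an invariant normal state. We conclude with Theorems \ref{main} and \ref{classification}.

2. Haagerup and Musat \cite{HaM09} construct a one-parameter family of hyperfinite factors of type $\III_0$ whose preduals are pairwise not completely isomorphic. By Theorem \ref{classification} with $p=1$, no two of their flows of weights are Markov equivalent. We apply the same theorem again with the given value of $p$.
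\end{proof}

\begin{remark}
Proposition \ref{existence} only uses that $T$ is real-linear. If $1<p<\infty$, a bi-Lipschitz embedding of $\Lp^p(\M)$ into the reflexive space $\Lp^p(\N)$ has a G\^ateaux derivative at some point, and this derivative is a real-linear isomorphic embedding \cite[Chapters 6 and 7]{BeL00}. For $1<p<\infty$ with $p\neq2$, Theorems \ref{main} and \ref{classification} therefore remain true with bi-Lipschitz embeddings and equivalences in place of linear ones.
\end{remark}

\end{document}
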